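\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Existence of solutions for the $H$-system with vanishing boundary data\\ and prescribed limit configuration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the $H$-system
\[
\left\{\begin{array}{ll}
\Delta u=2u_x\wedge u_y & \text{in } D,\\
u=g & \text{on }\partial D,
\end{array}\right.
\]
where $D$ is the unit disk and $u:D\to\R^3$. Brezis and Coron proved in 1985 that, as $g\to0$, the images of solutions with bounded energy converge either to the origin or to a finite connected union of unit spheres containing the origin. They asked whether every such union occurs. So far only unions in which each sphere passes through the origin have been obtained. First, we show that these configurations are isolated in energy: no other one appears below the level $24\pi$. Then, by means of branched bubbles and a uniform estimate for a linearized Dirac equation, we answer the question of Brezis and Coron affirmatively for all configurations. Our solutions are conformal immersions whose boundaries are nearly round Jordan curves, so the answer is the same for the Plateau problem.
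\end{abstract}

\section{Introduction}

We investigate the Dirichlet problem
\begin{equation}\label{H}
\left\{\begin{array}{ll}
\Delta u=2u_x\wedge u_y & \text{in } D,\\
u=g & \text{on }\partial D,
\end{array}\right.
\end{equation}
where $D\subset\R^2=\C$ is the unit disk, $u\in H^1(D,\R^3)$, and $\wedge$ is the vector product. The equation in \eqref{H} is called the $H$-system. Its weak solutions are smooth in $D$, see \cite{W1}. A solution which is a conformal immersion parametrizes a disk of constant mean curvature one, whose area is $\frac12\int_D|\nabla u|^2$.

If $\|g\|_{L^\infty}<1$, Hildebrandt \cite{Hi} found a small solution of \eqref{H}. For nonconstant $g$, a second, large solution was obtained by Brezis and Coron \cite{BC1}, see also Struwe \cite{St}. In contrast, Wente \cite{W2} proved that $u\equiv0$ is the only solution when $g=0$. Hence the large solutions have to blow up as $g\to0$. To describe this, we consider sequences with the following property:

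\smallskip
$(H)$\quad $u_n$ solves \eqref{H} with $g=g_n$, \ $\|g_n\|_{H^{1/2}}+\|g_n\|_{L^\infty}\to0$, \ and \ $\sup_n\int_D|\nabla u_n|^2<\infty$.
\smallskip

\noindent The Hausdorff limit of a subsequence of $\overline{u_n(D)}$ will be called a \emph{limit configuration}. The limit problem is
\begin{equation}\label{lim}
\Delta\omega=2\omega_x\wedge\omega_y\ \text{ in }\C,\qquad \int_\C|\nabla\omega|^2<\infty,
\end{equation}
and its nonconstant solutions are called \emph{bubbles}. In \cite{BC2}, Brezis and Coron showed that the bubbles are exactly the maps
\begin{equation}\label{class}
\omega=c+\Pi\Big(\frac pq\Big),\qquad \Pi(w)=\frac{(2\Re w,\,2\Im w,\,|w|^2-1)}{1+|w|^2},
\end{equation}
where $c\in\R^3$ and $p/q$ is a rational function of degree $d\geq1$. Moreover, $\int_\C|\nabla\omega|^2=8\pi d$. They also proved that every sequence satisfying $(H)$ splits into finitely many bubbles (see Lemma \ref{lemBC}), and deduced that a limit configuration is either $\{0\}$ or a finite connected union of unit spheres containing the origin. They asked about the converse:
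\begin{center}
\emph{Is every finite connected union of unit spheres containing the origin a limit configuration?}
\end{center}

The blow-up of the large solution, which produces one sphere, was analyzed by Isobe \cite{Is}. For nonconstant mean curvature we refer to Caldiroli and Musina \cite{CaM}. Chanillo and Malchiodi \cite{CM} gave a positive answer to the question when \emph{each} of the spheres passes through the origin, by a finite-dimensional reduction with bubbles of degree one. They left the other configurations open and suggested that bubbles of higher degree might produce them. Recently, Fang, Wei, Zheng and Zhou \cite{FWZZ} constructed solutions with bubbles of degree two concentrating at distinct points. The corresponding spheres again pass through the origin. A difficulty with higher degrees was found by Guerra, Lamy and Zemas \cite{GLZ}, who showed that bubbles of degree at least three can be degenerate. We know of no earlier example of a limit configuration containing a sphere that misses the origin.

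Two of our proofs resemble an argument in a recent paper of Shan, Shuai, Yang and Ye \cite{SSYY}, where the ground state level of the complex Schr\"odinger--Newton equation is proved to be isolated. They normalize a sequence of differences of solutions to have norm one. Its weak limit belongs to the kernel of the linearized operator and is orthogonal to this kernel, so it is zero. On the other hand, the compactness of the lower order terms prevents the norm from being lost, which is a contradiction. Arguments of this type have a long history. We apply such an argument twice, along sequences that bubble. In \cite{SSYY} the orthogonality is arranged by translations and phase rotations. Here it is replaced by a conservation law in the first application, and by branching of high order in the second.

We begin with an isolation result for the configurations of Chanillo and Malchiodi.

\begin{thm}\label{th1}
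Suppose that $\{u_n\}$ satisfies $(H)$ and $\limsup_{n}\int_D|\nabla u_n|^2<24\pi$. Then each limit configuration of $\{u_n\}$ is either $\{0\}$ or a union of at most two unit spheres, each of which passes through the origin.
\end{thm}

In particular, two intersecting spheres, one of which misses the origin, can never be obtained with multiplicity one. To prove Theorem \ref{th1}, we study a bubble $\omega$ concentrating at the point $0$ on top of a solution $u$. After normalization on the neck, we find the relation
\begin{equation}\label{obs}
u_z(0)\cdot\lim_{z\to\infty}z^2\omega_z(z)=0,
\end{equation}
where the dot is the complex bilinear product on $\C^3$. If $u$ and $\omega$ are both bubbles of degree one, then \eqref{obs} forces the two spheres to coincide. Relations of this kind were obtained for harmonic maps by Yin \cite{Y}.

The relation \eqref{obs} is empty when $u$ is branched at $0$. It turns out that sufficiently high branching removes every obstruction, and this leads to our main result.

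\begin{thm}\label{th2}
Let $\cS\subset\R^3$ be a connected union of finitely many unit spheres with $0\in\cS$. Then there exist an integer $k\geq1$ and solutions $u_n\in C^\infty(\overline D,\R^3)$ of \eqref{H}, with boundary values $g_n$, such that

$(i)$ $u_n$ is a conformal immersion of $\overline D$, and $g_n$ is an embedding of $\partial D$;

$(ii)$ $ng_n$ converges in $C^\infty(\partial D)$ to a constant speed parametrization of a round circle;

$(iii)$ $\int_D|\nabla u_n|^2\to8\pi k$;

$(iv)$ $u_n(\overline D)\to\cS$ in the Hausdorff distance.
\end{thm}

The proof uses a tower of bubbles, all concentrating at the center of the disk. We write conformal solutions in terms of a spinor, so that the $H$-system becomes a cubic Cauchy--Riemann equation, and we impose no boundary condition on it. The main point is to invert the linearized operator uniformly while a new bubble shrinks (see Lemma \ref{lemlin}). The normalized sequence of the adjoint problem now has two weak limits. The outer one vanishes by unique continuation. The inner one is a solution on the bubble that decays at a rate we are free to choose, so it vanishes too, whether or not the bubble is degenerate. The price of the fast decay is that the solution which receives the bubble must be branched to high order. We therefore choose the degrees from the innermost bubble outwards, and we glue in the opposite order.

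Together with the result of Brezis and Coron, Theorem \ref{th2} determines all limit configurations.

\begin{thm}\label{th3}
A set is a limit configuration of some sequence satisfying $(H)$ if and only if it is $\{0\}$ or a finite connected union of unit spheres containing the origin. The same holds if the solutions are required to be conformal immersions that embed $\partial D$.
\end{thm}

It is natural to ask what happens without the bound on the energy. Our last result shows that many more sets appear, for example every closed ball of radius at least one that contains the origin and is a union of unit spheres.

\begin{thm}\label{th4}
Let $K\subset\R^3$ be a compact connected set which is a union of unit spheres and contains the origin. Then there are solutions $u_n\in C^\infty(\overline D,\R^3)$ of \eqref{H} satisfying $(i)$ of Theorem \ref{th2}, such that $g_n\to0$ in $C^\infty(\partial D)$ and $u_n(\overline D)\to K$ in the Hausdorff distance.
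\end{thm}

\begin{rem}
Theorem \ref{th2} confirms the suggestion about higher degrees made in \cite{CM}. We do not determine the least possible $k$ for a given $\cS$. Theorem \ref{th1} only shows that $k\ge3$ as soon as one of the spheres misses the origin.
\end{rem}

\begin{rem}
Weighted estimates on necks are a standard tool for gluing constant mean curvature surfaces, see for instance \cite{MP}. In the classical constructions from spheres \cite{Ka}, the spheres are tangent and are joined by catenoidal necks, whereas here they may meet at any angle. The removal of obstructions by allowing zeros and poles of high order is reminiscent of the smoothing of trees of rational curves in \cite{KMM}.
\end{rem}

The rest of the paper has three sections. Section \ref{s2} contains the neck analysis and the proof of Theorem \ref{th1}. In Section \ref{s3} we establish the uniform linear estimate, glue one bubble, and iterate this step to obtain Theorem \ref{th2}. Theorems \ref{th3} and \ref{th4} are deduced in Section \ref{s4}. Throughout, $D_r$ is the open disk with center $0$ and radius $r$, and $C$ denotes constants independent of $n$ and $\e$.

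\section{Proof of Theorem \ref{th1}}\label{s2}

With $u_z=\frac12(u_x-iu_y)$, the $H$-system reads
\begin{equation}\label{Hc}
u_{z\bar z}=i\,\overline{u_z}\wedge u_z .
\end{equation}
In particular, $u_z\cdot u_z$ is holomorphic. We first recall the global compactness theorem of Brezis and Coron.

\begin{lem}[\cite{BC2}]\label{lemBC}
Suppose that $\{u_n\}$ satisfies $(H)$. Then, along a subsequence, there are bubbles $\omega^1,\dots,\omega^l$, $l\ge0$, with $\omega^j(\infty)=0$, points $a^j_n\in D$ and scales $\e^j_n\to0$ such that
\[
u_n-\sum_{j=1}^l\omega^j\Big(\frac{\cdot-a_n^j}{\e_n^j}\Big)\to0\ \text{ in }H^1(D)\cap L^\infty(D),\qquad
\int_D|\nabla u_n|^2\to\sum_{j=1}^l\int_\C|\nabla\omega^j|^2 .
\]
Moreover, $\operatorname{dist}(a_n^j,\partial D)/\e_n^j\to\infty$, and for $i\ne j$,
\[
\frac{\e_n^i}{\e_n^j}+\frac{\e_n^j}{\e_n^i}+\frac{|a_n^i-a_n^j|}{\e_n^i+\e_n^j}\to\infty .
\]
\end{lem}

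We also use the small energy estimate for the $H$-system (the proof in \cite{SU} applies). There is $\eta_0>0$ such that every solution on a disk $B(z_0,2s)$ with $\int_{B(z_0,2s)}|\nabla u|^2\le\eta_0$ satisfies
\begin{equation}\label{small}
s^j\|\nabla^ju\|_{L^\infty(B(z_0,s))}\le C_j\|\nabla u\|_{L^2(B(z_0,2s))},\qquad j\ge1 .
\end{equation}

In the next two lemmas, $u_n$ and $u$ are smooth solutions of the $H$-system in $D$, $\omega$ is a bubble, $\e_n\to0$, and
\begin{equation}\label{neck}
\big\|\nabla\big(u_n-u-\omega(\cdot/\e_n)\big)\big\|_{L^2(D)}\to0 .
\end{equation}
By \eqref{small}, $\nabla u_n\to\nabla u$ in $C^\infty_{loc}(D\setminus\{0\})$ and $\nabla(u_n(\e_n\,\cdot))\to\nabla\omega$ in $C^\infty_{loc}(\C)$. Also,
\begin{equation}\label{mid}
|z_n|\,|\nabla u_n(z_n)|\to0\quad\text{whenever }z_n\to0\text{ and }|z_n|/\e_n\to\infty .
\end{equation}
Write $z=e^{t+i\theta}$ and set
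\[
W_n(t,\theta):=z\,\partial_zu_n=\tfrac12(\partial_tu_n-i\partial_\theta u_n).
\]
Then \eqref{Hc} becomes
\begin{equation}\label{W}
(\partial_t+i\partial_\theta)W_n=F_n:=2i\,\overline{W_n}\wedge W_n .
\end{equation}
We denote the Fourier coefficients in $\theta$ by $W_n^j(t)$ and $F_n^j(t)$, $j\in\mathbb Z$. Since $u_n$ solves the equation in the whole disk, Stokes' theorem gives
\[
\int_0^{2\pi}\partial_tu_n\,d\theta=2\int_{D_{e^t}}\partial_xu_n\wedge\partial_yu_n=\int_0^{2\pi}\big(u_n-u_n(e^t)\big)\wedge\partial_\theta u_n\,d\theta .
\]
Therefore
\begin{equation}\label{flux}
|W_n^0(t)|\le C\max_\theta|W_n(t,\theta)|^2 .
\end{equation}
This estimate plays the role of the orthogonality condition.

\begin{lem}\label{lemdecay}
For $\log\e_n\le t\le-1$, we have $|W_n(t,\theta)|\le C\mu_n(t)$, where
\[
\mu_n(t):=e^{3t/4}+(\e_ne^{-t})^{3/4}.
\]
\end{lem}

\begin{proof}
Suppose that the maximum of $|W_n|/\mu_n$ on this cylinder tends to infinity along a subsequence, and let it be attained at $(t_n,\theta_n)$. Within any fixed distance of the two ends, $W_n$ is bounded and $\mu_n$ is bounded away from zero. Hence $t_n\to-\infty$ and $t_n-\log\e_n\to\infty$. By \eqref{mid}, $\lambda_n:=|W_n(t_n,\theta_n)|\to0$. Define
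\[
w_n(t,\theta):=\lambda_n^{-1}W_n(t_n+t,\theta).
\]
Then $|w_n(0,\theta_n)|=1$ and $|w_n(t,\theta)|\le\mu_n(t_n+t)/\mu_n(t_n)\le e^{3|t|/4}$, on cylinders that exhaust $\R\times\mathbb S^1$. By \eqref{W},
\[
(\partial_t+i\partial_\theta)w_n=2i\lambda_n\overline{w_n}\wedge w_n\to0\quad\text{locally uniformly}.
\]
By interior estimates, a subsequence of $w_n$ converges locally uniformly to a holomorphic map $w_0$ on $\R\times\mathbb S^1$ with $|w_0|\le e^{3|t|/4}$. Its Laurent expansion shows that $w_0$ is constant. By \eqref{flux}, the mean of $w_n(0,\cdot)$ is $O(\lambda_n)$, so $w_0=0$. This contradicts $|w_n(0,\theta_n)|=1$.
\end{proof}

Since $\omega(1/\zeta)$ is smooth at $\zeta=0$, we may define
\[
a:=u_z(0),\qquad b:=\lim_{z\to\infty}z^2\omega_z(z).
\]

\begin{lem}\label{lemab}
Under assumption \eqref{neck}, we have $a\cdot b=0$.
\end{lem}

\begin{proof}
Put $s_n:=\frac12\log\e_n$. By \eqref{W} and Lemma \ref{lemdecay}, for $\log\e_n\le t\le -1$,
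\begin{equation}\label{modes}
(e^{-jt}W_n^j)'=e^{-jt}F_n^j,\qquad |F_n|\le C\big(e^{3t/2}+\e_n^{3/2}e^{-3t/2}\big).
\end{equation}
Fix $T\geq1$. Integrating the equation for $j=1$ over $[s_n,-T]$, we get
\[
\big|\e_n^{-1/2}W_n^1(s_n)-e^{T}W_n^1(-T)\big|\le C\big(e^{-T/2}+\e_n^{1/4}\big).
\]
As $n\to\infty$, $e^TW_n^1(-T)$ tends to the mean of $u_z$ on the circle $|z|=e^{-T}$. Letting $T\to\infty$, we obtain $\e_n^{-1/2}W_n^1(s_n)\to a$. Similarly, integrating the equation for $j=-1$ over $[\log\e_n+T,s_n]$, we get
\[
\big|\e_n^{-1/2}W_n^{-1}(s_n)-e^{T}W_n^{-1}(\log\e_n+T)\big|\le C\big(e^{-T/2}+\e_n^{1/4}\big).
\]
The second term on the left tends to the mean of $z^2\omega_z$ on the circle $|z|=e^T$. Hence $\e_n^{-1/2}W_n^{-1}(s_n)\to b$.

For the other modes we use \eqref{modes} with the inequalities of Minkowski and Bessel:
\begin{align*}
\Big(\sum_{j\ge2}|W_n^j(s_n)|^2\Big)^{1/2}&\le C\e_n+C\int_{s_n}^{-1}e^{2(s_n-t)}\max_\theta|F_n|\,dt\le C\e_n^{3/4},\\
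\Big(\sum_{j\le-2}|W_n^j(s_n)|^2\Big)^{1/2}&\le C\e_n+C\int_{\log\e_n}^{s_n}e^{2(t-s_n)}\max_\theta|F_n|\,dt\le C\e_n^{3/4}.
\end{align*}
Finally, $|W_n^0(s_n)|\le C\e_n^{3/4}$ by \eqref{flux}. We conclude that
\[
\e_n^{-1/2}W_n(s_n,\cdot)\to ae^{i\theta}+be^{-i\theta}\quad\text{in }L^2(\mathbb S^1).
\]
The function $W_n\cdot W_n=z^2\,\partial_zu_n\cdot\partial_zu_n$ is holomorphic in $D$ and vanishes at $0$. So its mean on the circle $t=s_n$ is zero. Dividing by $\e_n$ and passing to the limit, we find $2a\cdot b=0$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{th1}.}
We apply Lemma \ref{lemBC} to a subsequence whose images converge. The sum of the degrees of the bubbles is at most two. If $l=0$, the limit configuration is $\{0\}$. If $l=1$, it is the sphere $\omega^1(\C\cup\{\infty\})$, which contains $\omega^1(\infty)=0$.

Let $l=2$. Then both bubbles have degree one. Denote their image spheres by $S^1$ and $S^2$; both contain the origin. We may assume that $\e_n^2\le\e_n^1$. If $|a_n^1-a_n^2|/\e_n^1\to\infty$, then the $j$-th rescaled bubble tends to zero uniformly on the set $|z-a_n^j|\ge\frac12|a_n^1-a_n^2|$. Hence the limit configuration is $S^1\cup S^2$.

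Otherwise, we may assume that $(a_n^2-a_n^1)/\e_n^1\to z_0\in\C$, and then $\e_n:=\e_n^2/\e_n^1\to0$. In this case the limit configuration is $S^1\cup(\omega^1(z_0)+S^2)$. The maps $u_n(a_n^2+\e_n^1\,\cdot)$ satisfy \eqref{neck} with $u=\omega^1(\cdot+z_0)$ and $\omega=\omega^2$. Since both bubbles are conformal and unbranched, the vectors $a,b\in\C^3$ are nonzero and $a\cdot a=b\cdot b=0$. By Lemma \ref{lemab}, they span an isotropic subspace of $\C^3$. Such a subspace has dimension one, so $b\in\C a$.

A direct computation with \eqref{class} shows that, at a regular point of any bubble $\omega$, the center of its image sphere is
\[
\omega+\frac{i\,\overline{\omega_z}\wedge\omega_z}{|\omega_z|^2}.
\]
The last term depends only on the complex line spanned by $\omega_z$. Using this formula for $\omega^1$ at $z_0$, and for $\omega^2$ as $z\to\infty$, we see that $S^1$ and $\omega^1(z_0)+S^2$ have the same center. Thus the limit configuration is $S^1$.
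\qed

\section{Proof of Theorem \ref{th2}}\label{s3}

In this section we work with the spinor representation of surfaces, see \cite{Fr}. For $\psi=(\psi_1,\psi_2)\in\C^2$, put
\[
N(\psi):=|\psi|^2(-\bar\psi_2,\bar\psi_1),\qquad
\Phi(\psi):=\big(\psi_1^2-\psi_2^2,\,-i(\psi_1^2+\psi_2^2),\,2\psi_1\psi_2\big),
\]
and consider the equation
\begin{equation}\label{D}
\psi_{\bar z}=N(\psi).
\end{equation}
Bounded distributional solutions of \eqref{D} are smooth, and uniform convergence of solutions implies convergence in $C^\infty_{loc}$. The differential $N'(\psi)$ is a real linear map with $|N'(\psi)|\le3|\psi|^2$.

\begin{lem}\label{lemspin}
$(i)$ If $\psi$ solves \eqref{D} in a disk, then there is a map $u$ into $\R^3$, unique up to a constant, with $u_z=\Phi(\psi)$. It is a weakly conformal solution of the $H$-system, and $|\nabla u|^2=8|\psi|^4$.

$(ii)$ Let $\omega=c+\Pi(p/q)$ be a bubble, where $p,q$ are coprime polynomials. Assume that $p'q-pq'=h^2$ for a polynomial $h$. Then
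\[
\chi:=h\,\frac{(\bar q,\bar p)}{|p|^2+|q|^2}
\]
solves \eqref{D} in $\C$, satisfies $\Phi(\chi)=\omega_z$, and $|\chi(z)|\le C(1+|z|)^{-1}$.
\end{lem}

\begin{proof}
$(i)$ We have $\Phi\cdot\Phi=0$ and $|\Phi|^2=2|\psi|^4$. Using \eqref{D}, one computes
\[
\partial_{\bar z}\Phi(\psi)=2|\psi|^2\big(-2\Re(\psi_1\bar\psi_2),\,-2\Im(\psi_1\bar\psi_2),\,|\psi_1|^2-|\psi_2|^2\big)=i\,\overline{\Phi(\psi)}\wedge\Phi(\psi).
\]
This vector is real, so the form $\Phi\,dz+\overline\Phi\,d\bar z$ is closed. Its primitive $u$ satisfies \eqref{Hc}.

$(ii)$ The map $\chi_0(w)=(1,\bar w)/(1+|w|^2)$ solves \eqref{D}, and $\Phi(\chi_0)=\Pi_w$. Where $q\neq0$, we have $\chi=\frac hq\,\chi_0(\frac pq)$ and $(\frac pq)'=(\frac hq)^2$. The two identities follow from the chain rule and extend by continuity. If $d=\max\{\deg p,\deg q\}$, then $\deg h\le d-1$, which gives the decay.
\end{proof}

We call $\chi$ the \emph{spinor} of the bubble $\omega$. The rescaled map
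\[
\chi_\e(z):=\e^{-1/2}\chi(z/\e)
\]
also solves \eqref{D}, and $\Phi(\chi_\e)=\partial_z[\omega(z/\e)]$. For $0<\e\le1$, put
\[
\rho(z):=(\e^2+|z|^2)^{1/2}.
\]
Then
\begin{equation}\label{chi}
|\chi_\e|\le C\e^{1/2}\rho^{-1}\le C\rho^{-1/2}.
\end{equation}

The following consequence of Carleman's similarity principle will be needed, see \cite[Section 2]{FHS}.

\begin{lem}\label{lemuc}
Let $U\subset\C$ be open and connected, and let $B$ be a locally bounded measurable family of real linear maps of $\C^2$. Suppose that $\xi\in L^2_{loc}(U,\C^2)$ solves $\xi_z+B\xi=0$ and $\xi\not\equiv0$. Then $\xi$ is continuous, and near each $z_0\in U$ the function $|\xi(z)|$ is comparable to $|z-z_0|^j$ for some integer $j\geq0$.
\end{lem}

Now fix an integer $m\ge0$, and let $\chi$ be either the spinor of a bubble or zero. For a map $y$ with values in $\C^2$, define
\[
B[y](z)\,w:=z^{-m}N'(y(z))(z^mw),\qquad w\in\C^2,\ z\ne0 .
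\]
Then $|B[y]|\le3|y|^2$. We write $B^T$ for the transpose with respect to the real inner product of $\C^2=\R^4$. The next lemma is our substitute for the nondegeneracy of the bubble.

\begin{lem}\label{lemker}
There is $\sigma\in\{\frac12,\frac32,\frac52,\dots\}$, depending only on $\chi$ and $m$, such that $\xi=0$ is the only solution of
\begin{equation}\label{ker}
\xi_z+B[\chi]^T\xi=0\ \text{ in }\C,\qquad (1+|z|)^\sigma\xi\in L^2(\C).
\end{equation}
\end{lem}

\begin{proof}
For $\sigma>0$, let $\mathcal K_\sigma$ be the real vector space of solutions of \eqref{ker}. For $\xi\in\mathcal K_\sigma$, set $\tilde\xi(\zeta):=\xi(1/\zeta)$. Then
\[
\tilde\xi_\zeta=\zeta^{-2}B[\chi]^T(1/\zeta)\,\tilde\xi\quad\text{for }\zeta\neq0,\qquad \int_{D}|\zeta|^{-2\sigma-4}|\tilde\xi|^2<\infty .
\]
The coefficient of this equation is bounded, because $|B[\chi]|\le C(1+|z|)^{-2}$. The equation also holds across $\zeta=0$, since a distribution in $H^{-1}_{loc}$ supported at one point is zero. Thus $\mathcal K_\sigma$ lies in the kernel of a first order elliptic operator on the Riemann sphere, and it has finite dimension. The spaces $\mathcal K_\sigma$ decrease as $\sigma$ increases, so they are eventually constant. If $\xi$ belongs to all of them, then $\tilde\xi$ vanishes to infinite order at $\zeta=0$. Lemma \ref{lemuc} then gives $\xi=0$.
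\end{proof}

From now on $\sigma$ is the number given by Lemma \ref{lemker}, and $\|\cdot\|_2$ is the norm of $L^2(\C)$.

\begin{lem}\label{lemflat}
For all $\e\in(0,1]$ and $\xi\in C_c^\infty(\C,\C^2)$, we have $\|\rho^\sigma\xi\|_2\le C\|\rho^{\sigma+1}\xi_z\|_2$.
\end{lem}

\begin{proof}
By scaling we may take $\e=1$. Write $z=e^{t+i\theta}$ and $\eta:=e^{(\sigma+1)t}\xi$. Then $\eta\in H^1(\R\times\mathbb S^1)$, and
\[
\big\||z|^\sigma\xi\big\|_2^2=\iint|\eta|^2\,dt\,d\theta,\qquad
\big\||z|^{\sigma+1}\xi_z\big\|_2^2=\frac14\iint\big|(\partial_t-i\partial_\theta-\sigma-1)\eta\big|^2dt\,d\theta .
\]
On $e^{i\tau t+ij\theta}$, the last operator acts as multiplication by $i\tau+j-\sigma-1$, which has modulus at least $\frac12$. By Plancherel's theorem, $\||z|^\sigma\xi\|_2\le4\||z|^{\sigma+1}\xi_z\|_2$. Moreover, $\|\nabla\xi\|_2=2\|\xi_z\|_2$, and the Poincar\'e inequality gives
\[
\|\xi\|_{L^2(D)}\le C\big(\|\nabla\xi\|_2+\|\xi\|_{L^2(D\setminus D_{1/2})}\big).
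\]
These estimates together prove the lemma.
\end{proof}

Let $\Omega$ be an open disk containing $0$, not necessarily centered at $0$, and let $\psi\in L^\infty(\Omega,\C^2)$. Put $\Omega':=D_{r'}$ with $r':=2\sup_\Omega|z|+1$. Define
\[
B_\e:=B[\psi+\chi_\e]\ \text{ in }\Omega,\qquad B_\e:=0\ \text{ in }\C\setminus\Omega .
\]
By \eqref{chi},
\begin{equation}\label{Bbd}
\rho\,|B_\e|\le C\Big(\rho+\frac\e\rho\Big)\mathbf 1_\Omega\le C .
\end{equation}
We come to the main estimate. Its proof resembles that of \cite[Theorem 1.1]{SSYY}.

\begin{lem}\label{lemlin}
There are $\e_0>0$ and $C>0$ such that, for $0<\e\le\e_0$ and $\xi\in C_c^\infty(\Omega',\C^2)$,
\[
\|\rho^\sigma\xi\|_2\le C\big\|\rho^{\sigma+1}(\xi_z+B_\e^T\xi)\big\|_2 .
\]
\end{lem}

\begin{proof}
If this is false, there are $\e_n\to0$ and $\xi_n\in C_c^\infty(\Omega',\C^2)$ such that
\begin{equation}\label{norm}
\|\rho_n^\sigma\xi_n\|_2=1,\qquad \big\|\rho_n^{\sigma+1}(\partial_z\xi_n+B_n^T\xi_n)\big\|_2\to0,
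\end{equation}
where $\rho_n$ and $B_n$ correspond to $\e_n$. By \eqref{Bbd}, $\|\rho_n^{\sigma+1}\partial_z\xi_n\|_2$ is bounded.

We first look at the scale one. By interior estimates, $\{\xi_n\}$ is bounded in $H^1_{loc}(\C\setminus\{0\})$. So a subsequence converges to some $\xi_0$, weakly in this space and strongly in $L^2_{loc}(\C\setminus\{0\})$. Since $\chi_{\e_n}\to0$ locally uniformly in $\C\setminus\{0\}$, the limit satisfies
\[
\partial_z\xi_0+\mathbf 1_\Omega B[\psi]^T\xi_0=0\quad\text{in }\C\setminus\{0\}.
\]
As $\xi_0$ vanishes outside $\Omega'$, Lemma \ref{lemuc} yields $\xi_0=0$.

Next we look at the scale $\e_n$. Set $\hat\xi_n(\zeta):=\e_n^{\sigma+1}\xi_n(\e_n\zeta)$. The norms in \eqref{norm} are invariant under this scaling. Therefore $\int(1+|\zeta|^2)^\sigma|\hat\xi_n|^2=1$, and $\{\hat\xi_n\}$ is bounded in $H^1_{loc}(\C)$. The rescaled coefficient satisfies
\[
\e_nB_n(\e_n\,\cdot)=B\big[\e_n^{1/2}\psi(\e_n\,\cdot)+\chi\big]\to B[\chi]\quad\text{in }L^\infty_{loc}(\C).
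\]
Hence a subsequence of $\hat\xi_n$ converges in $L^2_{loc}(\C)$ to a solution of \eqref{ker}. By Lemma \ref{lemker}, this limit is zero too.

Fix $R>1$. The two convergences show that the integral of $\rho_n^{2\sigma}|\xi_n|^2$ over the set $\{|z|\le R\e_n\}\cup\{|z|\ge1/R\}$ tends to zero. On the complement of this set, \eqref{Bbd} gives $\rho_n|B_n|\le C/R$ for large $n$. Consequently,
\[
\limsup_{n\to\infty}\|\rho_n^{\sigma+1}B_n^T\xi_n\|_2\le C/R .
\]
Since $R$ is arbitrary, \eqref{norm} implies that $\|\rho_n^{\sigma+1}\partial_z\xi_n\|_2\to0$. Lemma \ref{lemflat} then gives $\|\rho_n^\sigma\xi_n\|_2\to0$, which contradicts \eqref{norm}.
\end{proof}

We convert this estimate into a right inverse for the norm
\[
\|f\|_*:=\operatorname*{ess\,sup}_{z\in\Omega}\frac{|f(z)|}{|z|^m\rho(z)^\sigma}.
\]

\begin{lem}\label{leminv}
For $0<\e\le\e_0$ there is a real linear operator $G_\e$ with the following property. If $\|f\|_*<\infty$, then $v=G_\e f$ is continuous in $\Omega$, and
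\[
v_{\bar z}=N'(\psi+\chi_\e)v+f\ \text{ in }\Omega,\qquad \|v\|_*\le C\|f\|_* .
\]
\end{lem}

\begin{proof}
Put $f_0:=z^{-m}f$ in $\Omega$ and $f_0:=0$ elsewhere. Then $\|\rho^{-\sigma}f_0\|_2\le C\|f\|_*$. The formal adjoint of $\partial_{\bar z}-B_\e$ for the real inner product is $-(\partial_z+B_\e^T)$. By Lemma \ref{lemlin} and the Riesz representation theorem, there is $w$ with
\[
w_{\bar z}=B_\e w+f_0\ \text{ in }\Omega',\qquad \|\rho^{-\sigma-1}w\|_{L^2(\Omega')}\le C\|f\|_* .
\]
We choose the solution for which this norm is least, so that $w$ depends linearly on $f$.

Let $z_0\in\Omega$, $\rho_0:=\rho(z_0)$ and $U:=B(z_0,\rho_0/2)\subset\Omega'$. On $U$ we have $\rho_0/2\le\rho\le3\rho_0/2$, and $|B_\e|\le C/\rho_0$ by \eqref{Bbd}. We rescale $U$ to the unit disk and apply the interior $W^{1,2}$ and $W^{1,4}$ estimates for $\partial_{\bar z}$. This shows that $w$ is continuous and
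\[
|w(z_0)|\le C\big(\rho_0^{-1}\|w\|_{L^2(U)}+\rho_0\|f_0\|_{L^\infty(U)}\big)\le C\rho_0^\sigma\|f\|_* .
\]
Then $G_\e f:=z^mw$ has the required properties.
\end{proof}

We can now attach a bubble at a branch point. Define the integer
\begin{equation}\label{M}
M(\chi,m):=m+\sigma+\tfrac32 .
\end{equation}
It is essential that this number does not depend on $\psi$ or $\Omega$.

\begin{lem}\label{lemglue}
Let $\chi$ be the spinor of a bubble $\omega$, with $\chi=O(|z|^m)$ at $0$, and let $M=M(\chi,m)$. Let $\psi$ solve \eqref{D} in a neighborhood of $\overline{D_r}$, with $\psi=O(|z|^M)$ at $0$, and let $u_z=\Phi(\psi)$. Then, for small $\e>0$, there are a solution $\Psi_\e$ of \eqref{D} in $D_r$ with $\Psi_\e=O(|z|^m)$ at $0$, and a map $U_\e$ with $\partial_zU_\e=\Phi(\Psi_\e)$, such that
\begin{equation}\label{C1}
\big\|U_\e-u-\omega(\cdot/\e)+\omega(\infty)\big\|_{C^1(D_r)}\le C\e^{1/2}.
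\end{equation}
Moreover, $U_\e\to u$ in $C^\infty_{loc}(D_r\setminus\{0\})$.
\end{lem}

\begin{proof}
Take $\Omega=D_r$ and look for $\Psi_\e=\psi+\chi_\e+v$. Since $\psi$ and $\chi_\e$ both solve \eqref{D}, the equation for $v$ is
\[
v_{\bar z}=N'(\psi+\chi_\e)v+\mathcal E+\mathcal R(v),
\]
where
\begin{align*}
\mathcal E&:=N(\psi+\chi_\e)-N(\psi)-N(\chi_\e),\\
\mathcal R(v)&:=N(\psi+\chi_\e+v)-N(\psi+\chi_\e)-N'(\psi+\chi_\e)v .
\end{align*}
As $N$ is a homogeneous cubic polynomial, \eqref{chi} and \eqref{M} give
\[
|\mathcal E|\le C|\psi|\,|\chi_\e|\,\big(|\psi|+|\chi_\e|\big)\le C\e^{1/2}|z|^M\rho^{-3/2}\le C\e^{1/2}|z|^m\rho^\sigma .
\]
Hence $\|\mathcal E\|_*\le C\e^{1/2}$. If $\|v_1\|_*,\|v_2\|_*\le1$, then
\begin{align*}
|\mathcal R(v_1)-\mathcal R(v_2)|&\le C\big(|\psi+\chi_\e|+|v_1|+|v_2|\big)\big(|v_1|+|v_2|\big)|v_1-v_2|\\
&\le C\rho^{\sigma-1/2}\big(\|v_1\|_*+\|v_2\|_*\big)|v_1-v_2| .
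\end{align*}
Since $\sigma\geq\frac12$, it follows that
\[
\|\mathcal R(v_1)-\mathcal R(v_2)\|_*\le C\big(\|v_1\|_*+\|v_2\|_*\big)\|v_1-v_2\|_* .
\]
By Lemma \ref{leminv}, the map $v\mapsto G_\e(\mathcal E+\mathcal R(v))$ is a contraction of the ball $\{\|v\|_*\le C_0\e^{1/2}\}$ into itself, for a suitable constant $C_0$ and all small $\e$. Its fixed point gives a solution $\Psi_\e$ of \eqref{D}. Each of $\psi$, $\chi_\e$ and $v$ is $O(|z|^m)$ at $0$, and so is $\Psi_\e$.

Because $\Phi$ is quadratic, we have in $D_r$
\begin{align*}
|\Phi(\Psi_\e)-\Phi(\psi)-\Phi(\chi_\e)|&\le C|\psi||\chi_\e|+C|v|\big(|\psi|+|\chi_\e|+|v|\big)\\
&\le C\e^{1/2}\big(\rho^{M-1}+\rho^{\sigma-1/2}\big)\le C\e^{1/2}.
\end{align*}
This gives \eqref{C1} after a suitable choice of the additive constant in $U_\e$. Finally, $\Psi_\e\to\psi$ locally uniformly in $D_r\setminus\{0\}$, and hence in $C^\infty_{loc}(D_r\setminus\{0\})$. The last assertion follows.
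\end{proof}

The branch points are only auxiliary. The next lemma removes those which remain at the end.

\begin{lem}\label{lemimm}
Let $\psi$ solve \eqref{D} in a neighborhood of $\overline{D_r}$, and let $0<R<r$. Then $\psi$ is a limit in $C^\infty_{loc}(D_r)$ of solutions of \eqref{D} without zeros in $\overline{D_R}$.
\end{lem}

\begin{proof}
We use Lemma \ref{leminv} with $\chi=0$ and a fixed small $\e$, so that $\rho$ is bounded above and below. Let $z_0\in\overline{D_R}$ and $e\in\C^2$. The map
\[
v_0:=e+(\bar z-\bar z_0)\,N'(\psi(z_0))e
\]
satisfies $f:=N'(\psi)v_0-\partial_{\bar z}v_0=O(|z-z_0|)$. We translate $z_0$ to the origin and apply Lemma \ref{leminv} with $m=1$ to $f$. Adding the resulting map to $v_0$, we obtain a bounded continuous solution of
\begin{equation}\label{jac}
v_{\bar z}=N'(\psi)v\quad\text{in }D_r
\end{equation}
with $v(z_0)=e$. By compactness, there are finitely many such solutions $v_1,\dots,v_L$ of \eqref{jac} whose values span $\C^2$ over $\R$ at every point of $\overline{D_R}$.

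Let $G$ be the operator of Lemma \ref{leminv} for $m=0$ and $\Omega=D_r$. We apply the implicit function theorem, in the space of bounded continuous maps on $D_r$, to the equation
\[
y=\sum_{j=1}^L\tau_jv_j+G\big(N(\psi+y)-N(\psi)-N'(\psi)y\big).
\]
For small $\tau\in\R^L$ it has a solution $y_\tau$, smooth in $\tau$, with $y_0=0$ and $\partial_{\tau_j}y_\tau|_{\tau=0}=v_j$. Each $\psi+y_\tau$ solves \eqref{D}. By interior estimates, the map $(z,\tau)\mapsto\psi(z)+y_\tau(z)$ is smooth, and it is a submersion into $\C^2$ near $\overline{D_R}\times\{0\}$. Its zero set there is empty or a manifold of dimension $L-2$, so its projection to $\R^L$ has measure zero. It suffices to let $\tau\to0$ outside this projection.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{th2}.}
We divide the proof into four steps.

\smallskip
\emph{Step 1: a chain of spheres.} Since $\cS$ is connected, we can list all its spheres, with repetitions, as $S_1,\dots,S_\ell$, in such a way that $0\in S_1$ and $S_j\cap S_{j+1}\ne\varnothing$. Choose
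\[
P_0=0,\qquad P_j\in S_j\cap S_{j+1}\ \ (1\le j<\ell),\qquad P_\ell\in S_\ell .
\]
If $P_{j-1}=P_j$, we list $S_j$ twice and insert another point of $S_j$ between these two points. So we may assume that $P_{j-1}\ne P_j$ for all $j$. Let $c_j$ be the center of $S_j$. There are M\"obius maps
\[
T_j(w)=\frac{\alpha_jw+\beta_j}{\gamma_jw+\delta_j},\qquad \alpha_j\delta_j-\beta_j\gamma_j=1,
\]
such that $c_j+\Pi(T_j(0))=P_j$ for all $j$, and
\[
c_1+\Pi(T_1(1))=P_0,\qquad c_j+\Pi(T_j(\infty))=P_{j-1}\quad (j\ge2).
\]

\emph{Step 2: the degrees.} Given integers $m_j\ge0$, put $d_j:=2m_j+1$ and define the bubbles
\[
\omega_1(z):=c_1+\Pi\Big(T_1\Big(\frac{z^{d_1}}{(z+1)^{d_1}}\Big)\Big),\qquad
\omega_j(z):=c_j+\Pi\big(T_j(z^{d_j})\big)\quad(j\ge2).
\]
Then $\omega_j$ covers $S_j$ with degree $d_j$, and
\[
\omega_j(\infty)=P_{j-1},\qquad\omega_j(0)=P_j .
\]
For $j\ge2$, take $p=\alpha_jz^{d_j}+\beta_j$ and $q=\gamma_jz^{d_j}+\delta_j$. Then $p'q-pq'=d_jz^{2m_j}$. For $j=1$, take $p=\alpha_1z^{d_1}+\beta_1(z+1)^{d_1}$ and $q=\gamma_1z^{d_1}+\delta_1(z+1)^{d_1}$. Then $p'q-pq'=d_1z^{2m_1}(z+1)^{2m_1}$. By Lemma \ref{lemspin}, each $\omega_j$ has a spinor $\chi_j$, and $\chi_j=O(|z|^{m_j})$ at $0$. We now fix the integers by downward recursion:
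\[
m_\ell:=0,\qquad m_j:=M(\chi_{j+1},m_{j+1})\quad(j=\ell-1,\dots,1).
\]
Set $k:=d_1+\dots+d_\ell$.

\smallskip
\emph{Step 3: the tower.} Fix $R\geq1$ and an integer $s\geq1$, and write $d_H$ for the Hausdorff distance. We claim that for each $j\in\{1,\dots,\ell\}$ and each $\eta>0$ there are a solution $\psi$ of \eqref{D} in $D_{R+\ell+2-j}$, with $\psi=O(|z|^{m_j})$ at $0$, and a map $u$ with $u_z=\Phi(\psi)$, such that
\begin{equation}\label{ind}
\begin{aligned}
&|u(0)-P_j|<\eta,\qquad \big\|(u-\omega_1)(R\,\cdot)\big\|_{C^s(\partial D)}<\eta,\\
&d_H\big(u(\overline{D_R}),\ \omega_1(\overline{D_R})\cup S_2\cup\dots\cup S_j\big)<\eta,\\
&\Big|\int_{D_R}|\nabla u|^2-\int_{D_R}|\nabla\omega_1|^2-8\pi(d_2+\dots+d_j)\Big|<\eta .
\end{aligned}
\end{equation}
For $j=1$ we take $\psi=\chi_1$ and $u=\omega_1$. Suppose that the claim holds for some $j<\ell$, and let $(\psi,u)$ correspond to $\eta/2$. By the choice of $m_j$, Lemma \ref{lemglue} applies with $\omega=\omega_{j+1}$, $m=m_{j+1}$ and $r=R+\ell+1-j$. It gives $(\Psi_\e,U_\e)$ with $\Psi_\e=O(|z|^{m_{j+1}})$ at $0$.

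Put $e:=u(0)-P_j$, so that $|e|<\eta/2$. By \eqref{C1}, as $\e\to0$ we have, uniformly in $z$,
\[
U_\e(z)=\begin{cases}
u(z)+o(1),&\sqrt\e\le|z|\le R,\\
e+\omega_{j+1}(z/\e)+o(1),&|z|\le\sqrt\e .
\end{cases}
\]
Hence $U_\e(0)\to P_{j+1}+e$, and $U_\e(\overline{D_R})\to u(\overline{D_R})\cup(e+S_{j+1})$ in the Hausdorff distance. Since $\nabla[\omega_{j+1}(\cdot/\e)]\rightharpoonup0$ in $L^2$, \eqref{C1} also gives
\[
\int_{D_R}|\nabla U_\e|^2\to\int_{D_R}|\nabla u|^2+8\pi d_{j+1}.
\]
Finally, $U_\e\to u$ smoothly near $\partial D_R$. So $(\Psi_\e,U_\e)$ satisfies \eqref{ind} with $j+1$ in place of $j$ when $\e$ is small. This proves the claim.

For $j=\ell$, we apply Lemma \ref{lemimm} with $r=R+1$. The inequalities \eqref{ind} are preserved by $C^\infty_{loc}$-small perturbations. So we may assume in addition that $\psi$ has no zeros in $\overline{D_R}$. By Lemma \ref{lemspin}, $u$ is then a conformal immersion of $\overline{D_R}$.

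\smallskip
\emph{Step 4: conclusion.} Take $R=s=n$ and $\eta=n^{-2}$ in Step 3, and define $u_n(z):=u(nz)$ on $\overline D$. This is a conformal immersion that solves the $H$-system. As $n\to\infty$, we have $\omega_1(\overline{D_n})\to S_1$ and $\int_{D_n}|\nabla\omega_1|^2\to8\pi d_1$. Thus $(iii)$ and $(iv)$ follow from \eqref{ind}.

Since $z^{d_1}/(z+1)^{d_1}=1-d_1/z+O(|z|^{-2})$ at infinity, the map $\zeta\mapsto\omega_1(1/\zeta)$ is a smooth conformal immersion near $\zeta=0$. Its value there is $P_0=0$. Hence $n\,\omega_1(ne^{i\theta})$ converges in $C^\infty$ to a constant speed parametrization of a round circle. By \eqref{ind}, so does $ng_n$, which is $(ii)$. Embeddings form an open set in $C^1(\partial D,\R^3)$, so $g_n$ is an embedding for large $n$. Replacing the finitely many earlier terms by a later one, we obtain $(i)$.
\qed

\section{Proof of Theorems \ref{th3}--\ref{th4}}\label{s4}

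Both results follow quickly from Theorem \ref{th2}.

\medskip
\noindent\textbf{Proof of Theorem \ref{th3}.}
The necessity is the theorem of Brezis and Coron \cite{BC2} recalled in the introduction. Conversely, the set $\{0\}$ is the limit configuration of $u_n(z)=\Pi(z/n)-\Pi(0)$, and these maps are conformal embeddings. If $\cS$ is a finite connected union of unit spheres containing the origin, then the sequence given by Theorem \ref{th2} satisfies $(H)$ by $(ii)$ and $(iii)$. Its limit configuration is $\cS$, and it has the additional properties by $(i)$.
\qed

\medskip
\noindent\textbf{Proof of Theorem \ref{th4}.}
Fix $\delta\in(0,1)$. The centers of the unit spheres contained in $K$ form a bounded set. So there are unit spheres $S_1,\dots,S_\ell\subset K$, with $0\in S_1$, whose closed $\delta$-neighborhoods cover $K$. Join $i$ and $j$ by an edge when $\operatorname{dist}(S_i,S_j)\le2\delta$. Since $K$ is connected, the resulting graph is connected.

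For each edge choose $x\in S_i$ and $y\in S_j$ with $|x-y|\le2\delta$, and add the sphere $S_i+(y-x)$ to the collection. This sphere meets $S_j$ at $y$. It also meets $S_i$, because the distance between the two centers is less than $2$. We obtain a finite connected union $\cS_\delta$ of unit spheres with $0\in\cS_\delta$ and $d_H(\cS_\delta,K)\le2\delta$.

For $n\geq2$, we apply Theorem \ref{th2} to $\cS_{1/n}$. It yields a solution $u_n$ satisfying $(i)$, with $\|g_n\|_{C^n(\partial D)}\le1/n$ and $d_H(u_n(\overline D),K)\le3/n$. This finishes the proof.
\qed

\end{document}
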